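\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\renewcommand{\a}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\nx}[1]{\|#1\|_{L^2_x}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Stability of line solitons in the large]
{Stability of line solitons for the KP-II equation in $\R^2$\\
under arbitrary $L^2$ perturbations}
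\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Line solitons of the KP-II equation are known to be stable under small
perturbations that satisfy additional conditions of decay, regularity or
vanishing at low frequencies. In this paper, we prove orbital and asymptotic
stability for every perturbation in $L^2(\R^2)$, of any size. The distance to
the set of bent line solitons never exceeds three times its initial value.
As $t\to\infty$, the solution splits in $L^2(\R^2)$ into a line soliton with the
original amplitude, whose crest straightens, and a solution of finite mass which
leaves every half plane $x>\eps t$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
The KP-II equation
\begin{equation}\label{eq:KPII}
\pd_x(\pd_tu+\pd_x^3u+3\pd_x(u^2))+3\pd_y^2u=0\,,\qquad t\in\R\,,\ (x,y)\in\R^2\,,
\end{equation}
goes back to Kadomtsev and Petviashvili \cite{KP}, who asked whether the solitary
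waves of the KdV equation survive slow variations in a transverse direction.
With
$$\varphi_c(x)=c\sech^2\Big(\sqrt{\frac c2}\,x\Big)\,,\qquad c>0\,,$$
these waves are the line solitons $\varphi_c(x-2ct)$. The Cauchy problem for
\eqref{eq:KPII} is globally well posed in $L^2(\R^2)$ by Bourgain \cite{Bourgain},
and in $\varphi_c+L^2(\R^2)$ by Molinet, Saut and Tzvetkov \cite{MST}.

We first review what is known about stability. For the KdV equation, orbital
stability in $H^1$ is due to Benjamin \cite{Benjamin} and Bona \cite{Bona}, and
asymptotic stability to Pego and Weinstein \cite{PW} and Martel and Merle
\cite{MM}. Merle and Vega \cite{MV} lowered the regularity to $L^2$ by means of
the Miura transformation. In these results the perturbation has to be small,
since a large one can change the number of solitons.

For \eqref{eq:KPII}, spectral stability was shown in \cite{APS}, and inverse
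scattering around a line soliton was developed in \cite{VA}. Mizumachi and
Tzvetkov \cite{MT} extended the method of \cite{MV} to small perturbations in
$L^2(\R_x\times\mathbb{T}_y)$. In the plane, the crest bends and its position
must be allowed to depend on $y$. Mizumachi \cite{Mi1} proved stability in this
sense for small exponentially localized perturbations. In \cite{Mi2}, he treated
perturbations $v_0\in H^{1/2}(\R^2)\cap\pd_xL^2(\R^2)$ with
$$\|v_0\|_{L^2}+\||D_x|^{1/2}v_0\|_{L^2}+\||D_x|^{-1/2}|D_y|^{1/2}v_0\|_{L^2}$$
small, as well as those with $\|\la x\ra^sv_0\|_{H^1}$ small for an $s>1$. The
phase shift for polynomially localized data is analyzed in \cite{Mi3}. More
recently, Pompili \cite{Po} constructed the B\"acklund transform which adds a line
soliton to a small solution in $|D_x|^{1/2}L^2(\R^2)$. He deduced $L^2$ stability
on a manifold of codimension one in a small ball of a weighted space, with no
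assumption of extra smoothness. See \cite{Mi4} for the current state of the theory
of multi-line solitons.

The aim of this paper is to remove all these restrictions, including smallness.
For $u\in\varphi_{c_0}(x-x_0)+L^2(\R^2)$, we measure the distance to the set of
bent line solitons by
$$\bd(u)=\inf_{\gamma\in x_0+H^1(\R)}
\left(\|u-\varphi_{c_0}(x-\gamma(y))\|_{L^2(\R^2)}^2
+\sqrt{2c_0}\,\|\gamma_y\|_{L^2(\R)}^2\right)^{1/2}.$$
Our results are the following.

\begin{theorem}\label{thm:orbital}
Let $c_0>0$ and $v_0\in L^2(\R^2)$, and let $u$ be the solution of
\eqref{eq:KPII} with $u(0)=\varphi_{c_0}+v_0$. Then
$$\bd(u(t))\le 3\,\bd(u(0))\le 3\|v_0\|_{L^2(\R^2)}\quad\text{for every $t\in\R$.}$$
\end{theorem}

\begin{theorem}\label{thm:asymptotic}
Let $c_0$, $v_0$ and $u$ be as in Theorem~\ref{thm:orbital}. There exist a
$C^1$-function $X(t,y)$ and a solution $u_+\in C(\R;L^2(\R^2))$ of \eqref{eq:KPII}
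with $\|u_+(t)\|_{L^2}\le\|v_0\|_{L^2}$ such that for every $t\ge0$ and $k\ge0$,
\begin{gather}
\label{OS}
\|u(t)-\varphi_{c_0}(x-X(t,y))\|_{L^2(\R^2)}\le C\|v_0\|_{L^2}\,,\\
\label{phase-sup}
\|X_y(t)\|_{H^k(\R)}+\|X_t(t)-2c_0\|_{H^k(\R)}\le C_k\|v_0\|_{L^2}\,,
\end{gather}
and
\begin{gather}
\label{phase-lim}
\lim_{t\to\infty}\left(\|X_y(t)\|_{H^k(\R)}+\|X_t(t)-2c_0\|_{H^k(\R)}\right)=0\,,\\
\label{resolution}
\lim_{t\to\infty}\|u(t)-\varphi_{c_0}(x-X(t,y))-u_+(t)\|_{L^2(\R^2)}=0\,,\\
\label{AS}
\lim_{t\to\infty}\|u(t)-\varphi_{c_0}(x-X(t,y))\|_{L^2(x>\eps t)}=0
\quad\text{for every $\eps>0$.}
\end{gather}
Moreover, $\sup_y|X(t,y)-2c_0t|=o(t^{1/2})$ as $t\to\infty$. The constants depend
only on $c_0$, $k$ and an upper bound for $\|v_0\|_{L^2}$.
\end{theorem}

The proof of Theorem~\ref{thm:asymptotic} requires a decay property of large
solutions on the zero background.

\begin{theorem}\label{thm:decay}
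Let $u$ be the solution of \eqref{eq:KPII} with $u(0)\in L^2(\R^2)$. Then
$$\lim_{t\to\infty}\|u(t)\|_{L^2(x>\eps t)}=0\quad\text{for every $\eps>0$.}$$
\end{theorem}

\begin{remark}
Theorem~\ref{thm:asymptotic} contains the conclusions of
\cite[Theorems~1.1 and 1.2]{Mi2}, with the local amplitude $c(t,y)\equiv c_0$ and
the local phase shift $x(t,y)=X(t,y)$. It strengthens them even for small data.
In \cite{Mi2}, the quantities shown to vanish in $H^k(\R)$ are $c_y$ and $x_{yy}$,
and convergence holds in $x>x(t,y)-R$ for fixed $R$.
\end{remark}

\begin{remark}
The phase shift cannot be taken independent of $y$
(see \cite[Theorems~1.4 and 1.5]{Mi1}). The half plane in \eqref{AS} cannot be
replaced by $\R^2$, because $u_+\ne0$ whenever $v_0\ne0$
(Remark~\ref{rem:nonzero}). We do not claim that the constant $3$ is optimal, and
we obtain no rate of convergence.
\end{remark}

\begin{remark}
For small data, Theorem~\ref{thm:decay} follows from the virial identity of
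de~Bouard and Martel \cite{dBM}; see \cite{MT,Mi2}. For large data, decay in other
time dependent regions is studied in \cite{MMPP}. Chen \cite{Chen} has proved
scattering for large localized data, which gives Theorem~\ref{thm:decay} for those
data. He has also shown that solutions in $L^2(\R^2)$ need not scatter to linear
waves. In \eqref{resolution}, $u_+$ is a solution of the nonlinear equation.
\end{remark}

We now describe the method. Let $c_0=2$. Instead of linearizing around the line
soliton, we remove it by a Darboux transformation $g=u+2q_x$, where $q$ is a
solution of
\begin{equation}\label{eq:intro}
q_y=\pd_x(q_x+q^2+u)\,,\quad\text{or equivalently,}\quad
q_y=\pd_x(-q_x+q^2+g)\,,
\end{equation}
with $q+\tanh x\in L^2(\R_x)$. This is the Miura transformation of \cite{MV,MT}.
As in \cite{Po}, we read \eqref{eq:intro} as a forced Burgers equation in which
$y$ is the time. The function $g$ is a solution of \eqref{eq:KPII} in
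$L^2(\R^2)$. We never require it to lie in the scale invariant space used in
\cite{Po}, and no condition on $v_0$ arises.

The first equation in \eqref{eq:intro} is parabolic as $y$ increases. Its energy
identity gives $\|g\|_{L^2}\le\bd(u)$. The second equation is parabolic as $y$
decreases, and for it $-\tanh x$ is a viscous shock. Kang and Vasseur \cite{KV}
showed that viscous shocks of the Burgers equation are $L^2$-contractive up to a
shift, for perturbations of any size. Their argument gives
$\bd(u)\le3\|g\|_{L^2}$, and the shift is the position of the crest. Since
$\|g(t)\|_{L^2}$ is conserved, Theorem~\ref{thm:orbital} follows.

To prove Theorem~\ref{thm:decay}, we use a virial identity for the modified KP-II
equation (see \cite{KM} for this equation and its relation to \eqref{eq:KPII}).
Its flux is coercive even for large solutions. This settles the case of data that
decay exponentially as $x\to\infty$, and a monotonicity argument in the spirit of
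\cite{MM} reduces the general case to that one. Finally, $u_+$ is the binary
Darboux transform of $u$. It agrees with $u$ behind the soliton up to
exponentially small errors, which allows us to localize the contraction estimate.

The paper is organized as follows. Section~\ref{sec:prelim} collects facts on the
Cauchy problem and on the forced Burgers equation. In Section~\ref{sec:decomp}, we
construct $g$ and $u_+$. We prove Theorem~\ref{thm:orbital} in
Section~\ref{sec:L2} and estimate the phase shift in Section~\ref{sec:phase}.
Sections~\ref{sec:virial} and \ref{sec:proof} contain the proofs of
Theorems~\ref{thm:decay} and \ref{thm:asymptotic}. A uniqueness lemma is proved in
the appendix.

We close with some notation. All functions are real valued. We write $\|\cdot\|$
for the norm of $L^2(\R^2)$, and $\nx{\cdot}$ for the $L^2$-norm in $x$ at a fixed
$y$. The symbols $\int$ and $\iint$ stand for $\int_\R dx$ and $\int_{\R^2}dxdy$
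unless something else is indicated. Let
$$Q_\gamma(x)=\tanh(x-\gamma)\,,\quad Q=Q_0\,,\quad
\chi_\a(x)=(1+e^{-\a x})^{-1}\,,\quad \check f(x,y)=f(x,-y)\,,$$
and $\la x\ra=\sqrt{1+x^2}$. Thus $\varphi_2(x-\gamma)=2Q_\gamma'$. Note that
$0<\chi_\a'\le\a\chi_\a$, $|\chi_\a''|\le\a\chi_\a'$ and
$|\chi_\a'''|\le\a^2\chi_\a'$.

\section{Preliminaries}
\label{sec:prelim}
The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ preserves
\eqref{eq:KPII}. It multiplies $c_0$ by $\lambda^2$, and both $\|v_0\|$ and
$\bd(u)$ by $\lambda^{1/2}$. So we fix $c_0=2$ from now on. The reflection
$u\mapsto\check u$ also preserves \eqref{eq:KPII}.

\subsection{The Cauchy problem}
Let $u^0=0$ or $u^0=2Q_{4t}'$, and let $S=-\pd_x^3-3\pd_x^{-1}\pd_y^2$. By the
solution of \eqref{eq:KPII} with $u(0)=u^0(0)+v_0$ we mean $u=u^0+v$, where
\begin{equation}\label{eq:duhamel}
v(t)=e^{tS}v_0-3\int_0^te^{(t-\tau)S}\pd_x(v^2+2u^0v)(\tau)\,d\tau\,.
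\end{equation}
We use the following consequences of the contraction arguments of \cite{Bourgain}
and \cite[Theorem~1.2 and Section~4]{MST}. For $v_0\in L^2(\R^2)$,
\eqref{eq:duhamel} has a solution $v\in C(\R;L^2(\R^2))$, unique in a Bourgain
space. If $v_0\in H^j(\R^2)$ with $j\in\N$, then $v\in C(\R;H^j(\R^2))$. For each
$T$, the map $v_0\mapsto v$ is continuous from $L^2$ to $C([-T,T];L^2)$. If
$u^0=0$, this map is Lipschitz on bounded sets and $\|v(t)\|$ is conserved. In
that case we call $u$ an \emph{$L^2$-solution}.

We call $u$ \emph{regular} if $v_0\in\cD:=\pd_xC_0^\infty(\R^2)$. The set $\cD$ is
dense in $L^2(\R^2)$ and in $L^2(\R^2;(1+e^{\a x})dxdy)$. Indeed, the $x$-integral
of a test function can be cancelled by a wide flat bump placed in $x<0$.

\begin{lemma}\label{lem:regular}
Let $u$ be regular and $w=\pd_x^{-1}v_y$. Then $v$, $w$, $v_t\in C(\R;H^j(\R^2))$
for every $j$. Moreover, $\int_{|y|>y_0}\|v\|_{L^\infty_x}\,dy$ is bounded for
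$y_0\ge0$ and tends to $0$ as $y_0\to\infty$, locally uniformly in $t$.
\end{lemma}
\begin{proof}
By \eqref{eq:duhamel}, $\pd_x^{-1}v\in C(\R;H^j)$ for every $j$, which gives the
first assertion. For $\eta(y)=R\arctan(y/R)$, we have
$$\frac{d}{dt}\|\eta v\|^2=-6\iint\eta^2u^0_xv^2+12\iint\eta\eta'vw\,.$$
Gronwall's inequality and the limit $R\to\infty$ show that $\|\la y\ra v(t)\|$ is
locally bounded. Since
$\|v\|_{L^\infty_x}\le C\nx{v}^{3/4}\nx{v_{xx}}^{1/4}$ and
$\la y\ra^{-3/4}\in L^2(\R)$, H\"older's inequality gives the second assertion.
\end{proof}

The next lemma is proved in Appendix~\ref{sec:app}.
\begin{lemma}\label{lem:unique}
Let $g\in C(\R^3)$ satisfy \eqref{eq:KPII} in the sense of distributions. If
$\|g(t)\|+\|g(t)\|_{L^\infty}+\|g_x(t)\|_{L^\infty}$ is locally bounded in $t$,
then $g$ is an $L^2$-solution.
\end{lemma}

\subsection{The forced Burgers equation}
Let $b$ be a constant or $b=-Q_{x_0}$, so that $b_x\le0$. For $v\in L^2(\R^2)$,
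consider
\begin{equation}\label{eq:B}
p_y=\pd_x(p_x+2bp+p^2+v)\quad\text{on $\R^2$.}
\end{equation}
Solutions are always taken in
$L^\infty_{loc}(\R_y;L^2_x)\cap L^2_{loc}(\R_y;H^1_x)$. Since
\begin{equation}\label{eq:GN}
\|p\|_{L^\infty_x}^2\le\nx{p}\nx{p_x}\,,\qquad \int p^6\le\nx{p}^4\nx{p_x}^2\,,
\end{equation}
we have $p_y\in L^2_{loc}(\R_y;H^{-1}_x)$. Hence $p\in C(\R_y;L^2_x)$, and the
energy computations below are legitimate. In particular, if $\omega(x)$,
$\omega'$ and $\omega''$ are bounded, then
\begin{equation}\label{eq:B-weight}
\frac12\frac{d}{dy}\int\omega p^2+\int\omega p_x^2
=\int\Big(\frac{\omega''}{2}+\omega b_x-\omega'b\Big)p^2
-\frac23\int\omega'p^3-\int v(\omega p)_x\,.
\end{equation}
Let $\cZ$ be the Banach space of all $p\in C(\R_y;L^2_x)$ such that
$p_x\in L^2(\R^2)$ and $\nx{p(y)}\to0$ as $y\to\pm\infty$, with the norm
$\sup_y\nx{p(y)}+\|p_x\|$. By \eqref{eq:GN}, $\cZ\subset L^6(\R^2)$.

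\begin{lemma}\label{lem:energy}
Let $p$ be a solution of \eqref{eq:B} with $\nx{p(y)}\to0$ as $y\to-\infty$. Then
$p\in\cZ$,
\begin{gather}
\label{eq:B-id}
\|v+2p_x\|^2+4\iint|b_x|p^2=\|v\|^2\,,\\
\label{eq:B-ineq}
\nx{p(y_2)}^2+\|p_x\|_{L^2(y_1<y<y_2)}^2\le\nx{p(y_1)}^2+\|v\|_{L^2(y_1<y<y_2)}^2
\end{gather}
for $-\infty\le y_1<y_2\le\infty$.
\end{lemma}
\begin{proof}
Taking $\omega=1$ in \eqref{eq:B-weight}, we obtain \eqref{eq:B-ineq} and
$$2\frac{d}{dy}\nx{p}^2+\nx{v+2p_x}^2+4\int|b_x|p^2=\nx{v}^2\,.$$
It remains to show that $\nx{p(y)}\to0$ as $y\to\infty$. Let
$\eta(p)=\delta(\sqrt{p^2+\delta^2}-\delta)$. Then $0<\eta''\le1$,
$p\eta'-\eta\ge0$ and $0\le\eta\le\min(p^2,\delta|p|)$. Also $\eta\ge p^2/3$ if
$|p|\le\delta$. We have
$$\frac{d}{dy}\int\eta(p)=-\int\eta''(p)p_x(p_x+v)+2\int b_x(p\eta'(p)-\eta(p))
\le\frac14\nx{v}^2\,.$$
Given $\eps>0$, choose $y_1$ with $\|v\|^2_{L^2(y>y_1)}<\eps$, and then $\delta$
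with $\int\eta(p(y_1))<\eps$. Then $\int\eta(p(y))<2\eps$ for $y\ge y_1$. Since
$p_x\in L^2(\R^2)$, \eqref{eq:GN} gives a $y_2>y_1$ with
$\|p(y_2)\|_{L^\infty_x}\le\delta$. Thus $\nx{p(y_2)}^2\le6\eps$, and
$\nx{p(y)}^2\le7\eps$ for $y\ge y_2$ by \eqref{eq:B-ineq}.
\end{proof}

We do not need uniqueness for \eqref{eq:B}. The following compactness property
takes its place.
\begin{lemma}\label{lem:compact}
Let $v_j\to v$ in $L^2(\R^2)$, and let $p_j\in\cZ$ solve \eqref{eq:B} with $v_j$ in
place of $v$. Then a subsequence of $p_j$ converges in $\cZ$ to a solution of
\eqref{eq:B}.
\end{lemma}
\begin{proof}
By \eqref{eq:B-ineq}, $p_j$ is bounded in $\cZ$, and so $\pd_yp_j$ is bounded in
$L^2_{loc}(\R_y;H^{-1}_x)$. By the Aubin--Lions lemma, a subsequence converges in
$L^2_{loc}(\R^2)$ to a solution $p$ of \eqref{eq:B}. It satisfies
$\nx{p(y_1)}\le\|v\|_{L^2(y<y_1)}$, so $p\in\cZ$ by Lemma~\ref{lem:energy}.

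Use \eqref{eq:B-weight} with a cutoff $0\le\omega\le1$ which is $0$ for $|x|<R/2$
and $1$ for $|x|>R$. For $|y_1|\le y_0$ and $R\ge1$, we get
$$\int_{|x|>R}p_j(x,y_1)^2\,dx\le\|v_j\|^2_{L^2(y<-y_0)}
+\|v_j\|^2_{L^2(|x|>R/2)}+\frac{C(y_0)}{R}\,.$$
Taking first $y_0$ and then $R$ large, we see that $p_j\to p$ in
$L^2_{loc}(\R_y;L^2_x)$. Along a further subsequence, $p_j(y)\to p(y)$ in $L^2_x$
for almost every $y$. The difference $h=p_j-p$ satisfies
$$\frac{d}{dy}\nx{h}^2+\nx{h_x}^2
\le2\|p_j+p\|_{L^\infty_x}^2\nx{h}^2+2\nx{v_j-v}^2\,.$$
By \eqref{eq:GN} and Gronwall's inequality, $p_j\to p$ in
$C(I;L^2_x)\cap L^2(I;H^1_x)$ for every compact interval $I$. Finally,
\eqref{eq:B-ineq} shows that the contribution of $|y|>y_0$ to the $\cZ$-norm of
$p_j$ is small if $y_0$ is large and $j\ge j(y_0)$.
\end{proof}

If $W>0$, $|W'|\le\a W$ and $f=W^{1/2}p$, then
$\int W|p|^3\le\nx{p}\nx{f}^{3/2}\nx{f_x}^{1/2}$ by \eqref{eq:GN}. Hence for every
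$\delta>0$,
\begin{equation}\label{eq:cubic}
\int W|p|^3\le\delta\int Wp^2+\delta^{-3}\nx{p}^4\int W(2p_x^2+\a^2p^2)\,.
\end{equation}

\begin{lemma}\label{lem:weighted}
For $\kappa$, $M>0$, there exists an $\a_0>0$ with the following property. Let
$0<\a\le\a_0$ and $\|v\|\le M$, and let $p\in\cZ$ solve \eqref{eq:B} with
$b=\kappa$. If $\omega=\chi_\a(x-x_0)$ or $\omega=e^{\a x}$, then
$$\iint(\omega p_x^2+\kappa\omega'p^2)\le4\iint\omega v^2\,.$$
\end{lemma}
\begin{proof}
Let $\omega=\chi_\a(x-x_0)$. We have $\nx{p}\le M$ by \eqref{eq:B-ineq}. Apply
\eqref{eq:cubic} with $W=\omega'\le\a\omega$ and $\delta=\kappa/4$. Then
\eqref{eq:B-weight} gives
\begin{multline*}
\frac12\frac{d}{dy}\int\omega p^2+\int(\omega p_x^2+\kappa\omega'p^2)\\
\le\Big(\frac14+C\a\Big)\int\omega p_x^2+\Big(\frac{3\kappa}{8}+C\a\Big)\int\omega'p^2
+(1+C\a)\int\omega v^2\,,
\end{multline*}
where $C=C(\kappa,M)$. Take $\a$ small and integrate in $y$. The case
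$\omega=e^{\a x}$ follows since
$e^{\a x_0}\chi_\a(x-x_0)\uparrow e^{\a x}$ as $x_0\to\infty$.
\end{proof}

\section{Decomposition of the perturbed line soliton}
\label{sec:decomp}
For a pair $(u,w)$ with $w_x=u_y$, let
$$L=\pd_y-\pd_x^2-u\,,\qquad B=\pd_t+4\pd_x^3+6u\pd_x+3u_x+3w\,.$$
Then $[L,B]$ is the multiplication by $u_t+u_{xxx}+6uu_x+3w_y$. The operators
associated with $(\check u,-\check w)$ are the reflections of $L^*$ and $-B^*$,
where $*$ denotes the formal adjoint. We recall the Darboux transformation (see
\cite{MS}). In the next lemma all functions are smooth in $(x,y)$, and $u$, $\psi$
and their spatial derivatives are $C^1$ in $t$.

\begin{lemma}\label{lem:darboux}
Suppose that $[L,B]=0$, $\psi>0$ and $L\psi=B\psi=0$. Let $q=\psi_x/\psi$,
$\cT=\pd_x-q$ and $g=u+2q_x$, and let $\tilde L$, $\tilde B$ be the operators
associated with $(g,w+2q_y)$. Then
$$\tilde L\cT=\cT L\,,\qquad \tilde B\cT=\cT B\,,\qquad [\tilde L,\tilde B]=0\,.$$
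In particular, $g$ satisfies \eqref{eq:KPII}. Moreover, with $s=u+q_x$,
\begin{equation}\label{eq:mKP}
q_y=\pd_x(s+q^2)\,,\qquad q_t=-\pd_x(q_{xx}+4q^3+6qs)-3s_y\,.
\end{equation}
\end{lemma}
\begin{proof}
The equations for $\psi$ read $(\log\psi)_y=s+q^2$ and
$$(\log\psi)_t=-q_{xx}-4q^3-6qs-3q_y-3w\,.$$
Differentiating in $x$, we get \eqref{eq:mKP}. Comparing coefficients and using
the first equation in \eqref{eq:mKP}, we see that $\tilde L\cT-\cT L$ and
$\tilde B\cT-\cT B$ are multiplication operators. They annihilate $\psi$, so they
vanish. Then $[\tilde L,\tilde B]\cT=\cT[L,B]=0$, and the multiplication operator
$[\tilde L,\tilde B]$ vanishes as well.
\end{proof}

We apply this on two backgrounds:
\begin{equation}\label{eq:backgrounds}
\begin{aligned}
&u^0=2Q_{4t}'\,, &&\psi^0=e^y\sech(x-4t)\,, &&b=-Q_{4t}\,;\\
&u^0=0\,, &&\psi^0=e^{\kappa x+\kappa^2y-4\kappa^3t}\,, &&b=\kappa\,.
\end{aligned}
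\end{equation}
In both cases $\psi^0$ is annihilated by the operators associated with $(u^0,0)$,
and we have $b=\psi^0_x/\psi^0$ and $u^0+2b_x=0$.

\begin{lemma}\label{lem:jost}
Let $u=u^0+v$ be regular. There is a positive solution $\psi=\psi^0m$ of
$L\psi=B\psi=0$ such that $1/m$ and all $\pd_x^i\pd_y^j\pd_t^lm$ with $l\le1$ are
continuous and bounded on $[-T,T]\times\R^2$ for every $T$. For each $t$,
$p=m_x/m$ belongs to $\cZ$ and solves \eqref{eq:B}. Moreover, $g=v+2p_x$ is an
$L^2$-solution.
\end{lemma}
\begin{proof}
All the estimates in this proof are locally uniform in $t$. The equation
$L(\psi^0m)=0$ is
\begin{equation}\label{eq:m}
m_y=m_{xx}+2bm_x+vm\,.
\end{equation}
Let $m^j$ be the bounded solution of \eqref{eq:m} on $y\ge-j$ with $m^j(-j)=1$. It
is $C^1$ in $t$, and $m^j-1$ is continuous in $y$ with values in every $H^i(\R_x)$.
By the maximum principle,
$$|\log m^j(x,y)|\le\int_{-\infty}^y\|v(y')\|_{L^\infty_x}\,dy'\,.$$
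By Lemma~\ref{lem:regular} and the maximum principle applied to $m^j-m^{j'}$, the
functions $m^j$ converge uniformly to a solution $m$ of \eqref{eq:m} on $\R^2$
with $\log m$ bounded. Interior parabolic estimates show that the spatial
derivatives converge too, and that those of $m$ are bounded.

Since $[L,B]=0$, the function $B(\psi^0m^j)/\psi^0$ solves \eqref{eq:m}. It is
bounded on bounded $y$-intervals, and it equals $6bv+3v_x+3w$ at $y=-j$. These
data tend to $0$ uniformly as $j\to\infty$. By the maximum principle, $B\psi=0$ in
the sense of distributions. This equation also gives the regularity in $t$.

The function $m^j_x/m^j$, extended by $0$ to $y<-j$, solves \eqref{eq:B} with the
forcing $v\mathbf{1}_{y>-j}$. By \eqref{eq:B-ineq} and Fatou's lemma,
$\nx{p(y_1)}\le\|v\|_{L^2(y<y_1)}$ and $p_x\in L^2(\R^2)$. Thus $p\in\cZ$ by
Lemma~\ref{lem:energy}. The last assertion follows from \eqref{eq:B-id} and
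Lemmas~\ref{lem:darboux} and \ref{lem:unique}.
\end{proof}

Now we turn to arbitrary perturbations of the line soliton.

\begin{proposition}\label{prop:decomp}
Let $u=2Q_{4t}'+v$ be the solution of \eqref{eq:KPII} with $v(0)=v_0\in L^2(\R^2)$.
There exist $p$, $p^*$, $n\in C(\R;\cZ)$ with the following properties.
\begin{enumerate}
\item[(i)] For each $t$, $p$ solves \eqref{eq:B} with $b=-Q_{4t}$. The function
$g=v+2p_x$ is an $L^2$-solution, and $q=p-Q_{4t}$ satisfies \eqref{eq:mKP} in the
sense of distributions.
\item[(ii)] Property \textup{(i)} holds with $(\check v,\check p^*)$ in place of
$(v,p)$.
\item[(iii)] The function $u_+=g-2n_x$ is an $L^2$-solution with $\|u_+\|=\|g\|$.
For each $t$, $n$ solves \eqref{eq:B} with $b=1$ and with $u_+$ in place of $v$.
\item[(iv)] Let $z=x-4t$, $P=p+p^*$, $\Pi(x)=\int_{4t}^xP\,dx'$ and
$\beta_0=1+Q(z)$. Then $n-p=\beta-\beta_0$, where $\beta>0$ is given by
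\begin{equation}\label{eq:beta}
\frac{\beta_0}{\beta}(x)=\int_x^\infty e^{\Pi(x')-\Pi(x)}\frac{Q'(x'-4t)}{1-Q(z)}\,dx'\,.
\end{equation}
\end{enumerate}
\end{proposition}
The weight in \eqref{eq:beta} has integral $1$. Differentiating \eqref{eq:beta},
we get $\beta_x=\beta(\beta+P-2Q(z))$, that is,
\begin{equation}\label{eq:beta-x}
\pd_x(\beta-\beta_0)=\beta P+(\beta-\beta_0)(\beta+\beta_0-2Q(z))\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
First, let $u$ be regular. Lemma~\ref{lem:jost} gives $\psi$, $m$, $p$ and $g$.
Applied to $\check u$, it gives a solution $\psi^*=e^{-y}m^*\sech z$ of
$L^*\psi^*=B^*\psi^*=0$. We put $p^*=m^*_x/m^*$. Then (i) and (ii) hold. Let
$$\Omega=\int_x^\infty\psi\psi^*\,dx'\,,\qquad \beta=\frac{\psi\psi^*}{\Omega}\,,
\qquad n=q-1+\beta\,.$$
Then (iv) holds, and $\pd_x\log(\Omega/\psi)=-1-n$.

Since $\cT^*=-\psi^{-1}\pd_x\psi$, we have $\cT^*(\Omega/\psi)=\psi^*$. By
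Lemma~\ref{lem:darboux}, $\cT^*\tilde L^*(\Omega/\psi)=L^*\psi^*=0$. So
$\psi\tilde L^*(\Omega/\psi)$ does not depend on $x$. It is a combination of
$\Omega$ and its derivatives with bounded coefficients, so it tends to $0$ as
$x\to\infty$. Hence $\tilde L^*(\Omega/\psi)=0$, and in the same way
$\tilde B^*(\Omega/\psi)=0$. We apply Lemma~\ref{lem:darboux} to $\check g$ and the
reflection of $\Omega/\psi$. It follows that $u_+=g-2n_x$ satisfies
\eqref{eq:KPII} and that
\begin{equation}\label{eq:n}
n_y=\pd_x(-n_x+2n+n^2+g)=\pd_x(n_x+2n+n^2+u_+)\,.
\end{equation}

Here $\Pi$ is bounded, because $P=\pd_x\log(mm^*)$. By \eqref{eq:beta},
$\beta\le C\beta_0$ and
$$|\beta-\beta_0|\le C\beta_0\int_x^\infty\frac{1-Q(x'-4t)}{1-Q(z)}|P(x')|\,dx'
\le C\int_x^\infty e^{-2(x'-x)}|P(x')|\,dx'\,.$$
With \eqref{eq:beta-x}, this gives $\|\beta-\beta_0\|_{H^1_x}\le C\nx{P}$, and
shows that $n_x$ and $n_{xx}$ are bounded. In particular, $\nx{n(y)}\to0$ as
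$y\to\pm\infty$. By \eqref{eq:n}, $-\check n$ solves \eqref{eq:B} with $b=-1$ and
the forcing $\check g$. Lemma~\ref{lem:energy} shows that $n\in\cZ$ and
$\|u_+\|=\|g\|$. Now (iii) follows from Lemma~\ref{lem:unique}.

Next, let $v_0\in L^2(\R^2)$. Choose $v_{0,j}\in\cD$ converging to $v_0$, and use
the subscript $j$ for the objects constructed above. By Lemma~\ref{lem:compact},
we may pass to a subsequence along which $p_j(0)$ and $p_j^*(0)$ converge in $\cZ$.
Then $g_j(0)$ converges in $L^2$. By Lemma~\ref{lem:compact} for $-\check n_j(0)$,
we may assume that $n_j(0)$ converges in $\cZ$ too. By well-posedness, $v_j$,
$g_j$, $v_j+2\pd_xp_j^*$ and $u_{+,j}$ converge in $C([-T,T];L^2)$ for every $T$.
The limits of the last three are $L^2$-solutions.

Let $t_j\to t$. Lemma~\ref{lem:compact}, applied after a translation by $4t_j$,
shows that $\{p_j(t_j)\}$ is relatively compact in $\cZ$. Any limit point $p(t)$
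satisfies $2p_x(t)=g(t)-v(t)$, which determines it. The same holds along any
subsequence. Hence $p_j$ converges in $C([-T,T];\cZ)$, and so do $p_j^*$ and $n_j$
for the same reason. All the equations pass to the limit. For \eqref{eq:beta}, we
use $|\Pi(x)|\le|z|^{1/2}\nx{P}$ and dominated convergence.
\end{proof}

In Sections~\ref{sec:L2}, \ref{sec:phase} and \ref{sec:proof}, we use the notation
of Proposition~\ref{prop:decomp}. Note that $g=u+2q_x$, that $q$ satisfies
\eqref{eq:intro}, and that $\|g(t)\|=\|g(0)\|\le\|v_0\|$ by \eqref{eq:B-id}.

\section{The $L^2(\R^2)$ estimate}
\label{sec:L2}
In this section, $t$ is fixed. The substitution $\xi=Q(x)$ and the spectral gap of
the Legendre operator give
$$\int Q'f^2-\frac12\Big(\int Q'f\Big)^2=\int_{-1}^1(f-\bar f)^2\,d\xi
\le\frac12\int_{-1}^1(1-\xi^2)f_\xi^2\,d\xi=\frac12\int f_x^2$$
for $f\in H^1(\R)$, where $\bar f=\frac12\int Q'f$. Thus for every $\gamma\in\R$,
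\begin{equation}\label{eq:poincare}
\int Q_\gamma'f^2\le\frac12\int f_x^2+\frac12\Big(\int Q_\gamma'f\Big)^2\,.
\end{equation}
Let $\gamma=\gamma(y)\in H^1_{loc}(\R)$ and $r=q+Q_\gamma$. By \eqref{eq:intro} and
$Q'=1-Q^2$,
\begin{align}
\label{eq:r-forward}
r_y&=\pd_x(r_x-2Q_\gamma r+r^2+u-2Q_\gamma')-\gamma_yQ_\gamma'\\
\label{eq:r-backward}
&=\pd_x(-r_x-2Q_\gamma r+r^2+g)-\gamma_yQ_\gamma'\,,
\end{align}
and $u-2Q_\gamma'=g-2r_x$. Let $\zeta(x)$ and $\zeta'$ be bounded, and let
$\rho=\zeta r$. Multiplying \eqref{eq:r-backward} by $\zeta^2r$, we obtain
\begin{equation}\label{eq:KV}
\begin{split}
\frac12\frac{d}{dy}\nx{\rho}^2={}&\nx{\rho_x}^2-\int Q_\gamma'\rho^2
-\gamma_y\int Q_\gamma'\zeta^2r-\int\zeta g(\rho_x+\zeta'r)\\
&+\int\Big\{(2\zeta\zeta'Q_\gamma-(\zeta')^2)r^2-\frac43\zeta\zeta'r^3\Big\}\,.
\end{split}
\end{equation}
The next lemma adapts the contraction argument of \cite{KV} to a forced equation
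on the whole line $y\in\R$.

\begin{lemma}\label{lem:shift}
For each $t$, there exists $\gamma=\gamma(t,\cdot)\in4t+H^1(\R)$ such that
$r=q+Q_\gamma\in\cZ$ satisfies
\begin{gather}
\label{eq:ode}
\gamma_y=-\int Q_\gamma'r\,,\\
\label{eq:r-est}
\sup_y\nx{r(y)}\le\|g\|\,,\qquad \|r_x-g\|^2+\|\gamma_y\|_{L^2(\R)}^2\le\|g\|^2\,.
\end{gather}
\end{lemma}
\begin{proof}
Since $\int Q'Q=0$, \eqref{eq:ode} is the ordinary differential equation
$\gamma_y=-\int Q'(x-\gamma)q(x,y)\,dx$. Its right hand side is bounded, continuous,
and Lipschitz in $\gamma$ uniformly in $y$. Let $\gamma^j$ be the solution with
$\gamma^j(j)=4t$, and let $r^j=q+Q_{\gamma^j}$. By \eqref{eq:KV} with $\zeta=1$ and
\eqref{eq:poincare},
$$\frac{d}{dy}\nx{r^j}^2\ge\nx{r^j_x}^2-2\int gr^j_x+(\gamma^j_y)^2
=\nx{r^j_x-g}^2+(\gamma^j_y)^2-\nx{g}^2\,.$$
Since $r^j(j)=p(j)$, we have for $y\le j$,
\begin{equation}\label{eq:rj}
\nx{r^j(y)}^2+\int_y^j\left\{\nx{r^j_x-g}^2+(\gamma^j_y)^2\right\}dy'
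\le\nx{p(j)}^2+\|g\|^2\,.
\end{equation}
In particular, $Q_{\gamma^j}-Q_{4t}=r^j-p$ is bounded in $L^2_x$, and so
$\gamma^j(y)$ is bounded uniformly in $j$ and $y\le j$. A subsequence of
$\gamma^j$ converges in $C^1_{loc}(\R)$ to a bounded solution $\gamma$ of
\eqref{eq:ode}. Since $\nx{p(j)}\to0$, \eqref{eq:rj} gives \eqref{eq:r-est}.

Finally, $Q_\gamma'-Q_{4t}'=r_x-p_x\in L^2(\R^2)$ and $\gamma$ is bounded. Hence
$\gamma-4t\in L^2(\R)$. It follows that $Q_\gamma-Q_{4t}\in\cZ$, and so $r\in\cZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbital}]
Since $\|g(t)\|$ is conserved and $\bd(u(0))\le\|v_0\|$, it suffices to show that
\begin{equation}\label{eq:equiv}
\|g(t)\|\le\bd(u(t))\le3\|g(t)\|\,.
\end{equation}
Let $\gamma\in4t+H^1(\R)$ be arbitrary, $r=q+Q_\gamma\in\cZ$ and $f=u-2Q_\gamma'$.
Then $g=f+2r_x$. Multiplying \eqref{eq:r-forward} by $4r$, we have
$$2\frac{d}{dy}\nx{r}^2+\nx{g}^2=\nx{f}^2-4\int Q_\gamma'(r^2+\gamma_yr)
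\le\nx{f}^2+2\gamma_y^2\,.$$
Integration in $y$ gives the first inequality in \eqref{eq:equiv}. For $\gamma$ as
in Lemma~\ref{lem:shift}, we have $f=-g-2(r_x-g)$, and by \eqref{eq:r-est},
$$\|f\|^2+2\|\gamma_y\|_{L^2(\R)}^2
\le(\|g\|+2\|r_x-g\|)^2+2(\|g\|^2-\|r_x-g\|^2)\le9\|g\|^2\,.$$
This proves the second inequality.
\end{proof}

\begin{remark}\label{rem:nonzero}
If $u_+=0$, then $g=0$. By Lemma~\ref{lem:shift} at $t=0$, we then have $\gamma=0$
and $r=0$, whence $v_0=0$.
\end{remark}

\section{Estimates for the local phase shift}
\label{sec:phase}
From now on, $\gamma$ and $r$ are those of Lemma~\ref{lem:shift}. They have been
chosen separately for each $t$. In this section, we replace $\gamma$ by a regular
function of $(t,y)$. Let $\|v_0\|\le M$, and let the constants depend on $M$. Put
$$\cE(t)^2=\|\gamma_y\|_{L^2(\R)}^2+\iint\la x-\gamma\ra^{-1}(r_x^2+g^2)\,.$$
By \eqref{eq:r-est}, $\|r_x\|\le2\|v_0\|$ and $\cE(t)^2\le6\|v_0\|^2$.

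\begin{lemma}\label{lem:X}
There exists a $C^1$-function $X(t,y)$ such that $\|X(0)\|_{L^2(\R)}\le C\|v_0\|$
and, for all $t$ and $k\ge0$,
$$\|X(t)-\gamma(t)\|_{L^2(\R)}+\|X_y(t)\|_{H^k(\R)}+\|X_t(t)-4\|_{H^k(\R)}
\le C_k\cE(t)\,.$$
\end{lemma}
\begin{proof}
For $f\in-Q+L^2(\R)$, let $\mu_f$ be the probability measure on $\R$ whose density
is proportional to $\exp\int_0^xf$, and let $\Gamma(f)=\int x\,d\mu_f$. If
$\|f+Q_c\|_{L^2}\le K$, this density is at most $C(K)e^{-|x-c|/2}$. The functional
$\Gamma$ is smooth, and $\Gamma^{(j)}(f)[h_1,\dots,h_j]$ is the joint cumulant of
$x-c$, $\int_c^xh_1,\dots,\int_c^xh_j$ with respect to $\mu_f$. Therefore
\begin{equation}\label{eq:Gamma}
|\Gamma^{(j)}(f)[h_1,\dots,h_j]|\le C(j,K)\prod_{i=1}^j\|\la x-c\ra^{-1}h_i\|_{L^\infty}\,.
\end{equation}
Moreover, $\Gamma(f)=0$ if $f$ is odd, and $\Gamma(f(\cdot-c))=\Gamma(f)+c$. Hence
$\Gamma'(f)[f_x]=-1$ if $f_x\in L^2$.

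Let $\theta\in C_0^\infty((-1,1)^2)$ be even in $x$ with $\iint\theta=1$. Write
$\bar q=\theta*q$ and $\bar Q_c=\theta*Q_c$ for the convolutions in $(x,y)$, where
$c$ is a constant. We define
$$X(t,y)=\Gamma(\bar q(t,\cdot,y))\,.$$
Substitute $q=r-Q_\gamma$ and $s=Q_\gamma'+g-r_x$ into the right hand side of the
second equation in \eqref{eq:mKP}. Since $Q''+4Q^3+6QQ'=4Q$, we obtain
\begin{equation}\label{eq:qt}
\begin{gathered}
q_t+4q_x=\pd_x(A-r_{xx})-3\pd_y(g-r_x)+3\gamma_yQ_\gamma''\,,\\
A=4r-4(q^3+Q_\gamma^3)-6Q_\gamma'r-6q(g-r_x)\,.
\end{gathered}
\end{equation}
This is an identity at a fixed time, and it holds also with $(4t,p)$ in place of
$(\gamma,r)$. In that form, since $p\in C(\R;\cZ)$, it shows that
$(t,y)\mapsto\pd_y^j(\bar q+Q)\in L^2(\R_x)$ is $C^1$ for every $j$. Thus all
$\pd_y^jX$ are $C^1$, and
\begin{equation}\label{eq:Xt}
X_y=\Gamma'(\bar q)[\bar q_y]\,,\qquad X_t-4=\Gamma'(\bar q)[\bar q_t+4\bar q_x]\,.
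\end{equation}

Fix $t$, and let
$$e(y)^2=\int_{y-1}^{y+1}\Big\{\gamma_y^2+\int\la x-\gamma\ra^{-1}(r_x^2+g^2)\Big\}\,dy'\,.$$
Then $\|e\|_{L^2(\R)}=\sqrt2\,\cE(t)$, and
$|\gamma(y')-\gamma(y)|\le e(y)\le C$ for $|y'-y|\le1$. By \eqref{eq:ode},
$r+\gamma_y/2=\frac12\int Q_\gamma'(x')(r(x)-r(x'))\,dx'$, so that
$$|r|\le C\la x-\gamma\ra\left(|\gamma_y|+\nx{\la x-\gamma\ra^{-1/2}r_x}\right).$$
Let $\Sigma$ be the square of side $2$ centered at $(x,y)$. It follows that the
$L^2(\Sigma)$-norms of $r$, $r_x$, $g$ and $\gamma_y$ are at most
$C\la x-\gamma(y)\ra e(y)$. The same bound holds for $\|A\|_{L^1(\Sigma)}$, because
$$|A|\le C\{|r|+|r|^3+(1+|r|)|g-r_x|\}\,,\qquad \|r\|_{L^6(\R^2)}+\|g-r_x\|\le C\,.$$
Now we convolve \eqref{eq:qt} and $q_y=r_y+\gamma_yQ_\gamma'$ with $\theta$, and
move all the derivatives onto $\theta$. For every $j\ge0$, this gives
$$|\bar q+\bar Q_{\gamma(y)}|+|\pd_y^{j+1}\bar q|+|\pd_y^j(\bar q_t+4\bar q_x)|
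\le C_j\la x-\gamma(y)\ra e(y)\,.$$
Also $\nx{\bar q+\bar Q_{\gamma(y)}}\le C$ by \eqref{eq:r-est}, and
$\Gamma(-\bar Q_c)=c$. By \eqref{eq:Gamma} with $c=\gamma(y)$, \eqref{eq:Xt} and the
chain rule,
$$|X-\gamma|+|\pd_y^{j+1}X|+|\pd_y^j(X_t-4)|\le C_je(y)\,.$$
This proves the estimate for general $t$.

At $t=0$, we have $\bar q+\bar Q_0=\theta*p$. This function is bounded in $L^2_x$,
and $|\theta*p|\le C\la x\ra e_0(y)$, where
$e_0(y)^2=\int_{y-1}^{y+1}\int(Q'p^2+p_x^2)\,dxdy'$. Hence $|X(0,y)|\le Ce_0(y)$, and
$\|e_0\|_{L^2(\R)}\le C\|v_0\|$ by \eqref{eq:B-id}.
\end{proof}

\begin{lemma}\label{lem:growth}
For $t\ge1$,
\begin{gather*}
\|\gamma(t)-4t\|_{L^2(\R)}+\|v(t)\|\le Ct\,,\\
\|\gamma(t)-4t\|_{L^\infty(\R)}+\sup_y\nx{p(t,y)}^2+\sup_y\nx{p^*(t,y)}^2\le Ct^{1/2}\,.
\end{gather*}
\end{lemma}
\begin{proof}
Integrating $X_t-4$ in time, we get $\|\gamma-4t\|_{L^2}\le Ct$ from
Lemma~\ref{lem:X}. Since $\|\gamma_y\|_{L^2}\le M$, the $L^\infty$ bound follows.
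Next, $v=g-2r_x+2(Q_\gamma'-Q_{4t}')$ and $p=r+Q_{4t}-Q_\gamma$. The bounds for $v$
and $p$ follow from \eqref{eq:r-est} and
$\nx{Q_\gamma-Q_{4t}}^2\le4|\gamma-4t|$. So far we have used only property (i) of
Proposition~\ref{prop:decomp}. By (ii), the bound for $p$ holds for $p^*$ too.
\end{proof}

\section{Virial estimates and proof of Theorem~\ref{thm:decay}}
\label{sec:virial}
In this section, $u$ is an $L^2$-solution with $\|u(0)\|\le M$, and
$\eps\in(0,1]$. We always assume $0<\a\le\sqrt{\eps/2}$. We begin with a version of
the virial estimate of \cite{dBM} in which smallness is needed only on the right
of a curve.

\begin{lemma}\label{lem:virial}
There exist positive constants $\delta=\delta(\eps)$ and $C_1=C_1(M,\eps)$ with the
following property. Let $\omega(\tau,x)=\chi_\a(x-x_0-\eps\tau)$. Let $\ell(\tau)$
be continuous or identically $+\infty$, and suppose that
$\|u(\tau)\|_{L^2(x>\ell(\tau))}^2\le2\delta$ for $\tau\in[0,t]$. Then
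$$\iint\omega u^2(t)\le\iint\omega u^2(0)
+C_1\int_0^t\iint_{x<\ell(\tau)}\omega_xu^2\,d\tau\,.$$
\end{lemma}
\begin{proof}
By approximation, it suffices to consider regular $u$, with $3\delta$ in place of
$2\delta$. Let $E=\iint\omega_x(u^2+u_x^2+w^2)$. From
$$(u^2)_t=\pd_x\{-(u^2)_{xx}+3u_x^2+3w^2-4u^3\}-6\pd_y(uw)\,,$$
we obtain
$$\frac{d}{d\tau}\iint\omega u^2\le-\frac\eps2E+4\iint\omega_x|u|^3\,.$$
Let $f=\omega_x^{1/2}u$. Since $\pd_y\int f^2=-2\int(\omega_xu)_xw$, we have
$\sup_y\nx{f}^2\le CE$. Hence $\iint f^6\le CE^3$ by \eqref{eq:GN}. For every
measurable $U\subset\R^2$, H\"older's inequality gives
$$\iint_U\omega_x|u|^3\le\|u\|_{L^2(U)}\|f\|_{L^2(U)}^{1/2}\|f\|_{L^6}^{3/2}
\le C\|u\|_{L^2(U)}\|f\|_{L^2(U)}^{1/2}E^{3/4}\,.$$
If $\delta$ is small, the set $x>\ell(\tau)$ contributes at most $\eps E/4$ to
$4\iint\omega_x|u|^3$. By Young's inequality, the set $x<\ell(\tau)$ contributes at
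most $\eps E/4+C_1\iint_{x<\ell(\tau)}\omega_xu^2$.
\end{proof}

The next estimate requires no smallness at all.

\begin{lemma}\label{lem:exp}
There exists $\a_1=\a_1(M,\eps)\in(0,\sqrt{\eps/2}\,]$ such that if $0<\a\le\a_1$,
then
$$\iint e^{\a(x-\eps t)}u(t)^2\le C_2\iint e^{\a x}u(0)^2\quad\text{for $t\ge0$,}$$
where $C_2$ depends only on $M$, $\eps$ and $\a$.
\end{lemma}
\begin{proof}
By density and Fatou's lemma, we may assume that $u$ is regular. Let
$W=e^{\a(x-\eps t)}$ and $N(t)=\iint Wu^2$. Use Lemma~\ref{lem:virial} with
$\ell=+\infty$ and Gronwall's inequality, multiply by $e^{\a x_0}$, and let
$x_0\to\infty$. We find that $N$ is locally bounded and
\begin{equation}\label{eq:N}
N(t)\le N(0)+C_1\int_0^tN(\tau)\,d\tau\,.
\end{equation}
Let $\kappa=\eps/\{32(1+2M^4)\}$, and let $p$ be given by Lemma~\ref{lem:jost} for
the second background in \eqref{eq:backgrounds}. We take
$\a_1\le\a_0(\kappa,M)$, so that by Lemma~\ref{lem:weighted},
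\begin{equation}\label{eq:p-N}
\iint W(p_x^2+\kappa\a p^2)\le4N(t)\,.
\end{equation}
By \eqref{eq:mKP} with $q=\kappa+p$ and $s=u+p_x$,
\begin{multline*}
2pp_t+\pd_y(4p^3+12\kappa p^2+6ps)\\
=-2pp_{xxx}+6ss_x+12\kappa(ps)_x+24\kappa(\kappa+p)pp_x\,.
\end{multline*}
In other words,
\begin{equation}\label{eq:mvirial}
(p^2)_t=\pd_x\{-(p^2)_{xx}+3p_x^2+3(s+2\kappa p)^2+8\kappa p^3\}
-\pd_y(4p^3+12\kappa p^2+6ps)\,.
\end{equation}
Since $p$ is bounded, \eqref{eq:p-N} shows that $p^2$, $p^3$, $p_x^2$ and $s^2$ are
integrable against $W$, locally uniformly in time. So we may multiply
\eqref{eq:mvirial} by $W$ times a cutoff function, integrate, and remove the
cutoff. The result is
$$\Big[\iint Wp^2\Big]_0^t
=-\a\int_0^t\iint W\{(\eps-\a^2)p^2+3p_x^2+3(s+2\kappa p)^2+8\kappa p^3\}\,d\tau\,.$$
We have $\nx{p}\le M$. By \eqref{eq:cubic} with $\delta=1$ and the choice of
$\kappa$,
$$8\kappa\int W|p|^3\le\frac\eps4\int W(p^2+p_x^2)\,.$$
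Since $u=(s+2\kappa p)-p_x-2\kappa p$, there is a $c=c(\eps)>0$ such that
$$c\a\int_0^tN(\tau)\,d\tau\le\iint e^{\a x}p(0)^2\le\frac{4}{\kappa\a}N(0)\,.$$
Inserting this into \eqref{eq:N} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\a=\a_1$, and let $\delta$ be as in Lemma~\ref{lem:virial}. For $t\ge0$, let
$Y(t)$ be the least $Y\ge0$ such that
\begin{equation}\label{eq:Y}
\|u(\tau)\|_{L^2(x>Y+2\eps\tau)}^2\le2\delta
\end{equation}
for every $\tau\in[0,t]$. It is finite because $u([0,t])$ is compact in $L^2$, and
it is nondecreasing in $t$. We will show that it is bounded.

Fix $t$ and $R\ge0$. We apply Lemma~\ref{lem:virial} with
$\ell(\tau)=Y(t)+2\eps\tau$ and $x_0=Y(t)+\eps t+R$. For $x<\ell(\tau)$, we have
$\omega_x\le\a e^{-\a R-\a\eps(t-\tau)}$. Writing $x_1(t)=Y(t)+2\eps t$, we get
\begin{equation}\label{eq:tail}
\|u(t)\|_{L^2(x>x_1(t)+R)}^2\le\sigma(t)+C_3e^{-\a R}\,,\qquad
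\sigma(t):=e^{-t}+2\iint\chi_\a(x-\eps t)u(0)^2\,,
\end{equation}
where $C_3=2C_1M^2/\eps$. Note that $\sigma(t)\to0$ as $t\to\infty$.

For large $t$, define $R(t)>0$ by $e^{-\a R(t)}=\sigma(t)$, and let
$f^t=u(t)\mathbf{1}_{x<x_1(t)+R(t)}$. By \eqref{eq:tail},
$$\|u(t)-f^t\|^2\le(1+C_3)\sigma(t)\,,\qquad
\|f^t\|_{L^2(x>x_1(t)+R)}^2\le(1+C_3)e^{-\a R}\quad(R\ge0)\,.$$
Hence $\iint e^{\a(x-x_1(t))/2}(f^t)^2$ is bounded uniformly in $t$. Let $U^t$ be
the $L^2$-solution with $U^t(0)=f^t$. By Lemma~\ref{lem:exp} with $\a/2$ in place
of $\a$,
$$\|U^t(T)\|_{L^2(x>x_1(t)+2\eps T)}^2\le C_4e^{-\a\eps T/2}\,,$$
where $C_4$ is independent of $t$ and $T$. Fix $T>0$ so that the right hand side
is at most $\delta$. The flow at time $T$ is Lipschitz on bounded sets, so
$\|u(t+T)-U^t(T)\|\to0$ as $t\to\infty$. Therefore there is a $t_0$ such that
\eqref{eq:Y} holds with $\tau=t+T$ and $Y=Y(t)$ for every $t\ge t_0$.

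Let $t\ge t_0+T$ and $\tau\in[t,t+T]$. Then \eqref{eq:Y} holds with $Y=Y(\tau-T)$,
and $Y(\tau-T)\le Y(t)$. Hence $Y(t+T)=Y(t)$, and $Y$ is bounded. Taking
$R=\eps t-Y(t)$ in \eqref{eq:tail}, we conclude that
$\|u(t)\|_{L^2(x>3\eps t)}\to0$. Since $\eps\in(0,1]$ is arbitrary, the theorem
follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:asymptotic}}
\label{sec:proof}
We return to the setting of Proposition~\ref{prop:decomp} and
Lemma~\ref{lem:shift}, with $\|v_0\|\le M$. By Lemma~\ref{lem:growth}, we may
assume that $t$ is so large that $\gamma(t,y)\ge3t$ for all $y$. We have the exact
identity
\begin{equation}\label{eq:remainder}
u-2Q_\gamma'-u_+=2\pd_x(n-r)\,.
\end{equation}
We estimate the right hand side separately in $x<2t$ and in $x>2t$.

\begin{lemma}\label{lem:left}
As $t\to\infty$, $\|n-r\|_{L^2(x<2t)}+\|\pd_x(n-r)\|_{L^2(x<2t)}\to0$.
\end{lemma}
\begin{proof}
We have $n-r=(\beta-\beta_0)+(Q_{4t}-Q_\gamma)$. The second term and its
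$x$-derivative are bounded by $Ce^{2(x-3t)}|\gamma-4t|$. By
Lemma~\ref{lem:growth}, they tend to $0$ in $L^2(x<2t)$.

For the first term, let $z=x-4t$, $K=\sup_y\nx{P}$ and
$\cN(y)^2=\int(Q'(z)P^2+P_x^2)$. By \eqref{eq:B-id} and Lemma~\ref{lem:growth},
$K^2\le Ct^{1/2}$ and $\|\cN\|_{L^2(\R)}\le C\|v(t)\|\le Ct$. Moreover,
$$|P|\le C\la z\ra^{1/2}\cN\,,\qquad |\Pi|\le C\la z\ra^{3/2}\cN\,,\qquad
|\Pi|\le K|z|^{1/2}\le\frac{|z|}{8}+2K^2\,.$$
Let $z\le0$, so that $1\le1-Q(z)\le2$ and $\beta_0\le2e^{2z}$. Restricting the
integral in \eqref{eq:beta} to $0<x'-4t<1$, we get
$\beta\le Ce^{4K^2}e^{2z+|z|/8}$. Using $|e^a-1|\le|a|e^{|a|}$ in \eqref{eq:beta},
we get
$$\Big|\frac{\beta_0}{\beta}-1\Big|\le Ce^{4K^2}\la z\ra^{3/2}e^{|z|/8}\cN\,.$$
These bounds and \eqref{eq:beta-x} give
$$|\beta-\beta_0|+|\pd_x(\beta-\beta_0)|\le Ce^{12K^2}e^z\cN(y)\quad\text{for $z\le0$.}$$
The $L^2(x<2t)$-norm of the right hand side is at most $Cte^{C\sqrt t-2t}$, which
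tends to $0$.
\end{proof}

\begin{lemma}\label{lem:right}
As $t\to\infty$, $\|r_x\|_{L^2(x>2t)}+\|\gamma_y\|_{L^2(\R)}\to0$.
\end{lemma}
\begin{proof}
First, we claim that
\begin{equation}\label{eq:flux}
\lim_{t\to\infty}\frac1t\iint_{t<x<2t}r^2=0\,.
\end{equation}
By Proposition~\ref{prop:decomp}~(iii), Lemma~\ref{lem:weighted} applies to $n$
with $\kappa=1$ and $\a=\a_0(1,M)$. Thus for every $x_0\ge t$,
$$\iint_{|x-x_0|<1}n^2\le C\iint\chi_\a(x-t)u_+(t)^2
\le C\left(\|u_+(t)\|_{L^2(x>t/2)}^2+M^2e^{-\a t/2}\right).$$
The right hand side tends to $0$ by Theorem~\ref{thm:decay}. Averaging over
$x_0\in[t,2t]$ and using Lemma~\ref{lem:left}, we obtain \eqref{eq:flux}.

Now use \eqref{eq:KV} with $\zeta(x)=\zeta_0(x/t)$, where $\zeta_0$ is smooth,
$0\le\zeta_0\le1$, $\zeta_0=0$ on $(-\infty,1]$ and $\zeta_0=1$ on $[2,\infty)$.
Since $\gamma\ge3t$, \eqref{eq:ode} gives
$$\Big|\gamma_y+\int Q_\gamma'\zeta^jr\Big|^2\le\int_{x<2t}Q_\gamma'\,\int Q_\gamma'r^2
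\le2e^{-2t}\int Q_\gamma'r^2\qquad(j=1,2)\,.$$
We apply \eqref{eq:poincare} to $\rho=\zeta r$ and use $|r|^3\le r^2+r^6$. Then
\eqref{eq:KV} yields
\begin{align*}
\frac12\frac{d}{dy}\nx{\rho}^2\ge{}&\frac14\nx{\rho_x}^2+\frac14\gamma_y^2\\
&-C\Big\{\int_{x>t}g^2+\frac1t\int_{t<x<2t}(r^2+r^6)+e^{-2t}\int Q_\gamma'r^2\Big\}\,.
\end{align*}
Integrate over $y\in\R$. There are no boundary terms because $r\in\cZ$. By
\eqref{eq:GN}, \eqref{eq:poincare}, \eqref{eq:ode} and \eqref{eq:r-est}, both
$\iint r^6$ and $\iint Q_\gamma'r^2$ are bounded uniformly in $t$. Hence
$$\|\rho_x\|^2+\|\gamma_y\|_{L^2(\R)}^2
\le C\Big(\|g(t)\|_{L^2(x>t)}^2+\frac1t\iint_{t<x<2t}r^2+\frac1t\Big)\,.$$
The right hand side tends to $0$ by Theorem~\ref{thm:decay} for $g$ and
\eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
Let $X$ be as in Lemma~\ref{lem:X} and $u_+$ as in Proposition~\ref{prop:decomp}.
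Then $\|u_+(t)\|=\|g(t)\|\le\|v_0\|$. We have
$$\|u-2Q_\gamma'\|\le3\|v_0\|\,,\qquad
\|Q_X'-Q_\gamma'\|\le C\|X-\gamma\|_{L^2(\R)}\le C\cE(t)\,.$$
Since $\cE(t)\le\sqrt6\,\|v_0\|$, \eqref{OS} and \eqref{phase-sup} follow from
Lemma~\ref{lem:X}.

For large $t$, we have $\la x-\gamma\ra\ge t$ if $x<2t$. So
$$\cE(t)^2\le\|\gamma_y\|_{L^2(\R)}^2+\|r_x\|_{L^2(x>2t)}^2+\|g\|_{L^2(x>2t)}^2
+\frac{5M^2}{t}\,.$$
By Lemma~\ref{lem:right} and Theorem~\ref{thm:decay}, $\cE(t)\to0$. This proves
\eqref{phase-lim}. It follows that $\|X(t)-4t\|_{L^2(\R)}=o(t)$, and then
$\|X(t)-4t\|_{L^\infty}=o(t^{1/2})$ by \eqref{eq:GN}.

Since $2n_x=g-u_+$, Theorem~\ref{thm:decay} gives $\|n_x\|_{L^2(x>2t)}\to0$. By
Lemmas~\ref{lem:left} and \ref{lem:right}, the right hand side of
\eqref{eq:remainder} tends to $0$ in $L^2(\R^2)$. As
$\|Q_X'-Q_\gamma'\|\to0$, we obtain \eqref{resolution}. Finally, \eqref{AS} follows
from \eqref{resolution} and Theorem~\ref{thm:decay} for $u_+$.
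\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:unique}}
\label{sec:app}
The function $g$ is weakly continuous in $t$ with values in $L^2(\R^2)$. Test
\eqref{eq:KPII} against functions whose spatial Fourier transforms are smooth and
compactly supported away from the line where the $x$-frequency vanishes. Such
functions are dense in $H^1(\R^2)$, and $\pd_x^{-1}$ and $e^{tS}$ preserve them.
Hence $g$ satisfies \eqref{eq:duhamel} with $u^0=0$, as an identity in
$H^{-1}(\R^2)$.

Let $\tilde g$ be a regular $L^2$-solution, $h=g-\tilde g$ and $a=g+\tilde g$. Let
$J$ be a mollifier in $x$. By \eqref{eq:duhamel} and the unitarity of $e^{tS}$,
$$\|Jh(t)\|^2=\|Jh(0)\|^2-6\int_0^t\iint Jh\,\pd_xJ(ah)\,d\tau\,.$$
Since $a_x$ is bounded, Friedrichs' lemma shows that $\pd_xJ(ah)-\pd_x(aJh)$ is
bounded in $L^2$ and tends to $0$ there as $J\to I$. Therefore
$$\|h(t)\|^2-\|h(0)\|^2=-3\int_0^t\iint a_xh^2\,d\tau=-6\int_0^t\iint g_xh^2\,d\tau\,.$$
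In the last step we used $a=2g-h$ and $\int h_xh^2=0$ for almost every $y$. By
Gronwall's inequality, $\|h(t)\|\le C(T)\|h(0)\|$ for $|t|\le T$, where $C(T)$
depends only on $g$ and $T$. Letting $\tilde g(0)\to g(0)$ in $L^2(\R^2)$, we see
that $g$ coincides with the $L^2$-solution with the initial datum $g(0)$. \qed

\end{document}
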